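\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Endpoint bounds for the Bergman projection]{Endpoint bounds for the Bergman projection on symmetric domains of tube type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the endpoint behavior of the Bergman projection on every irreducible bounded symmetric domain of tube type and rank $r\ge2$ in $\mathbb C^n$. The projection has restricted weak type $(p,p)$ at $p=\frac{3n-r}{2n}$ and $p=\frac{3n-r}{n-r}$, and no stronger Lorentz space estimate holds at either exponent. We also treat the standard weights. The main tool is a decoupling inequality for cones with no $\varepsilon$-loss, valid for every exponent above the critical one.
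\end{abstract}

\maketitle

\section{Introduction}

Let $D\subseteq\mathbb C^n$ be a domain and let $\B$ be its Bergman projection, the orthogonal projection of $L^2(D)$ onto the holomorphic functions. The $L^p$ theory of $\B$ asks two questions. For which $p$ is $\B$ bounded, and what remains true at the ends of that interval?

On the unit ball the interval is $(1,\infty)$ \cite{FR}, and $\B$ has weak type $(1,1)$ \cite{B}. McNeal \cite{M} obtained the weak-type bound on several classes of smooth domains. Stockdale and Wagner \cite{SW} proved it, with weights, on strongly pseudoconvex domains of class $C^4$. These results rest on Calder\'on--Zygmund theory, which is unavailable on the analogues of the ball in higher rank.

Let $\Omega\subseteq\R^n$ be an irreducible symmetric cone of rank $r\ge2$ with determinant $\Delta$, and put $m=\frac nr-1$. Examples are the light cones and the cones of positive definite matrices. For $\nu>m$, equip the tube $T_\Omega=\R^n+i\Omega$ with the measure $\Delta(y)^{\nu-m-1}dx\,dy$. Write $L^p_\nu$ and $L^{p,s}_\nu$ for the Lebesgue and Lorentz spaces, and $\B_\nu$ for the Bergman projection. The unweighted case is $\nu=m+1$. Set
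$$
p_\nu=2+\frac{\nu+1}{m}.
$$

B\'ekoll\'e and Bonami \cite{BB} showed that the interval of boundedness is smaller than $(1,\infty)$ for light cones. In every rank, $\B_\nu$ is known to be bounded on $L^p_\nu$ when $\max\{p,p'\}<2+\nu/m$; see \cite{BBGR,BBGRS}. For $\nu>1$, the interval is conjectured in \cite{BBGRS} to be $(p_\nu',p_\nu)$. In rank two this follows from the reduction in \cite{BBGR} and the decoupling theorem of Bourgain and Demeter \cite{BD}; see \cite{BN}, and see \cite{CP} for the later literature. We know of no earlier bound at the exponents $p_\nu$ and $p_\nu'$ in any rank $r\ge2$.

Our first main result gives the complete answer at both endpoints.

\begin{thm}\label{Main}
Let $\nu>\max\{m,1\}$, $p\in\{p_\nu,p_\nu'\}$, and $1\le s,t\le\infty$. The inequality
$$
\|\B_\nu f\|_{L^{p,t}_\nu}\le C\|f\|_{L^{p,s}_\nu},\qquad f\in L^2_\nu,
$$
holds for some $C$ if and only if $s=1$ and $t=\infty$.
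\end{thm}

Thus restricted weak type is the higher rank substitute for weak type $(1,1)$, and weak type fails at both ends. The hypothesis $\nu>1$ follows from $\nu>m$ unless $n=3$. Interpolation and duality show that $\B_\nu$ is bounded on $L^p_\nu$ exactly when $p_\nu'<p<p_\nu$. That consequence needs only Lemma \ref{Lossy} below; the work in this paper is at the endpoints.

Let $D$ be the circular bounded realization of $T_\Omega$, with generic norm $h$ and measure $h(z,z)^{\nu-m-1}dV$. For $\nu=m+1$, the two exponents are those in the abstract.

\begin{cor}\label{Bounded}
Theorem \ref{Main} holds with $T_\Omega$ replaced by $D$.
\end{cor}

We also obtain inequalities of Kolmogorov and Zygmund type.

\begin{cor}\label{KZ}
Let $\nu>\max\{m,1\}$ and $p\in\{p_\nu,p_\nu'\}$. On $D$, the projection $\B_\nu$ maps $L^{p,1}_\nu$ boundedly to $L^s_\nu$ for $0<s<p$. If $\alpha>p-1$, then
$$
\|\B_\nu f\|_{L^{p,\infty}_\nu}\le C\big(1+\big\||f|^p\log^\alpha(2+|f|)\big\|_{L^1_\nu}\big).
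$$
\end{cor}

The theorem of \cite{BD} loses an arbitrarily small power of the scale, which is fatal at an endpoint. Our second main result removes this loss. Let $\alpha\mapsto A_\alpha$ be a linear map from $\R^{n_0}$ to the symmetric $b\times b$ matrices, $b\ge1$. Let $\mathcal A\subseteq\R^{n_0}$ be a compact set on which $A_\alpha$ is positive definite, and fix $C_0\ge1$. Define
\begin{gather*}
\xi(\alpha,x,s)=\big(\alpha,\;A_\alpha x,\;\langle A_\alpha x,x\rangle+s\big)\in\R^{n_0}\times\R^b\times\R,\\
\Theta(x_0,K)=\{\xi(\alpha,x,s):\alpha\in\mathcal A,\ |x-x_0|\le C_0K^{-1},\ |s|\le C_0K^{-2}\}.
\end{gather*}
The spectrum of a function is the support of its Fourier transform.

\begin{thm}\label{Dec}
Let $2+\frac4b<p<\infty$ and let $K\ge1$ be a power of $2$. If $f_x$ has spectrum in $\Theta(x,K)$ for each $x\in K^{-1}\Z^b\cap[-1,1]^b$, then
$$
\Big\|\sum_xf_x\Big\|_p^p\le CK^{b(p-2)-2}\sum_x\|f_x\|_p^p,
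$$
with $C$ independent of $K$.
\end{thm}

For $A_\alpha=\alpha I$ this is Wolff's inequality for the light cone \cite{W} with no $\varepsilon$. The closest results we know are the $\varepsilon$-removal arguments of Tao \cite{T} for restriction and of Killip and Vi\c san \cite{KV} for exponential sums, the logarithmic bound for the parabola in \cite{GMW}, and the endpoint estimates for the wave equation in \cite{HNS}. We borrow the pruning of wave packets from \cite{W,GMW}, and the Littlewood--Paley reduction from \cite{BBGR}. We do not treat reducible domains or domains that are not of tube type.

We write $A\lesssim B$ when $A\le CB$ with $C$ depending only on fixed parameters, $A\approx B$ when both inequalities hold, and $\langle w\rangle=(1+|w|^2)^{1/2}$.

Section \ref{SecB} deduces Theorem \ref{Main} from Theorem \ref{Dec}. Section \ref{SecD}, which is independent of Section \ref{SecB} and reuses some letters, proves Theorem \ref{Dec}. Section \ref{SecC} proves the corollaries.

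\section{The Bergman Projection}\label{SecB}

\subsection{Setup}
We use Ishi's matrix model \cite{I} (see also \cite[Section 3]{GI}) for the dual cone $\mathcal C$ of $\Omega$. There are spaces $V_{kj}$ of real $n_k\times n_j$ matrices, $1\le j<k\le r$, such that
$$
V_{lk}V_{kj}\subseteq V_{lj},\qquad V_{lj}V_{kj}^t\subseteq V_{lk}\quad(j<k<l),\qquad vv^t=|v|^2I\quad(v\in V_{kj}).
$$
The cone $\mathcal C$ consists of the positive definite block matrices with scalar diagonal blocks and lower blocks in the $V_{kj}$. Since $\Omega$ is irreducible and symmetric, every $V_{kj}$ has dimension $d=2m/(r-1)$.

Let $H$ be the group of lower triangular block matrices $S$ whose $k$th row has diagonal block $t_kI$, $t_k>0$, and off-diagonal part $v_k\in\bigoplus_{j<k}V_{kj}=\R^{b_k}$. Here $b_k=(k-1)d$. The group acts simply transitively on $\mathcal C$ by $S\cdot\xi=S\xi S^t$, with Jacobian $\chi(S)^{m+1}$, where $\chi(S)=\prod t_k^2$. Put $\chi(SS^t)=\chi(S)$. Let $\tr\xi$ be the sum of the $r$ diagonal scalars of $\xi$, and let $|S|^2=\tr SS^t=\sum(t_k^2+|v_k|^2)$.

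The points of $\Omega$ are the functionals $y_T(\xi)=\tr(T\cdot\xi)$, $T\in H$. Up to a constant,
$$
d\lambda:=\Delta(y)^{\nu-m-1}dy=\chi(T)^\nu d_RT,\qquad d_RT=\prod_kt_k^{-1-(2m-b_k)}\,dT,
$$
and $d_RT$ is right Haar measure. With the Fourier transform taken in $x$, the Paley--Wiener theorem \cite[Chapter XIII]{FK} gives
\begin{equation}\label{PW}
\widehat{\B_\nu F}(\xi,y)=c\,1_{\mathcal C}(\xi)\chi(\xi)^\nu e^{-\langle y,\xi\rangle}\int_\Omega e^{-\langle y',\xi\rangle}\widehat F(\xi,y')\,d\lambda(y').
\end{equation}

Let $\Lambda=\{S\in H:t_k\in2^{\Z},\ v_k\in t_k\Z^{b_k}\text{ for all }k\}$. In block form with respect to the last row,
\begin{equation}\label{Prod}
\begin{pmatrix}B&0\\v&t\end{pmatrix}\begin{pmatrix}B'&0\\v'&t'\end{pmatrix}=\begin{pmatrix}BB'&0\\vB'+tv'&tt'\end{pmatrix}.
\end{equation}
By induction on the rows, $H=\Lambda U$ for a compact neighborhood $U$ of the identity. Likewise $\sup_T\#(\Lambda\cap TU')<\infty$ for every compact $U'$. Hence there are $\varphi_S\ge0$, $S\in\Lambda$, with $\sum\varphi_S^2=1$ on $\mathcal C$, such that the functions $\varphi_S(S\cdot\xi)$ form a bounded set in $C_c^\infty(\mathcal C)$.

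For a sequence $f=(f_S)_{S\in\Lambda}$ of functions on $\R^n$, define
$$
\|f\|_{(p)}^p=\sum_S\chi(S)^{-\nu}\|f_S\|_p^p,\qquad \mathcal Ef(\cdot,y)=\sum_S\big(e^{-\langle y,\xi\rangle}\varphi_S\widehat{f_S}\big)^\vee.
$$
Write $\mathcal E=\sum_{j\ge0}\mathcal E_j$. At $y=y_T$, the operator $\mathcal E_j$ keeps the terms with $2^{-j}\le t_r(TS)<2^{1-j}$ if $j\ge1$, and those with $t_r(TS)\ge1$ if $j=0$.

Theorem \ref{Main} rests on two propositions.

\begin{prop}\label{Pieces}
If $1<p\le2$, then $\|\mathcal Ef\|_{L^p_\nu}\lesssim\|f\|_{(p)}$. If $p$ is close enough to $p_\nu$, then
$$
\|\mathcal E_jf\|_{L^p_\nu}\lesssim4^{-jm(p_\nu/p-1)}\|f\|_{(p)}.
$$
\end{prop}

\begin{prop}\label{Examples}
There are $G_j\in L^2_\nu$ such that, for $p=p_\nu$, $1\le s,t\le\infty$ and $j,J\ge1$,
$$
\|G_j\|_{L^{p,1}_\nu}\lesssim1,\quad\|\B_\nu G_j\|_{L^{p,t}_\nu}\gtrsim j^{1/t},\quad
\Big\|\sum_{j=1}^JG_j\Big\|_{L^{p,s}_\nu}\lesssim J^{1/s},\quad\Big\|\B_\nu\sum_{j=1}^JG_j\Big\|_{L^{p,\infty}_\nu}\gtrsim J.
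$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{Main}]
Since $\B_\nu$ is self-adjoint, duality reduces us to $p=p_\nu$. Necessity follows from Proposition \ref{Examples}.

By \eqref{PW}, $\B_\nu F=\mathcal Ef$ with $f_S=c\chi^\nu(D)(\mathcal E^*F)_S$, where the adjoint refers to the pairing $\sum_S\int f_S\overline{g_S}$. For $p\ge2$, the first part of Proposition \ref{Pieces} at $p'$ gives
$$
\sum_S\chi(S)^{\nu(p-1)}\|(\mathcal E^*F)_S\|_p^p\lesssim\|F\|^p_{L^p_\nu},\qquad\text{and so}\qquad\|f\|_{(p)}\lesssim\|F\|_{L^p_\nu}.
$$

We now use Bourgain's interpolation argument \cite{Bo}. Let $|F|\le1_A$ and take $p_0<p_\nu<p_1$ close to $p_\nu$. Estimate $\sum_{j\ge J}\mathcal E_jf$ in $L^{p_0}_\nu$ and $\sum_{j<J}\mathcal E_jf$ in $L^{p_1}_\nu$. Writing $|\cdot|_\nu$ for the weighted measure, we get
$$
|\{|\B_\nu F|>\sigma\}|_\nu\lesssim\sum_{i=0,1}4^{-Jm(p_\nu-p_i)}\sigma^{-p_i}|A|_\nu.
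$$
For $\sigma\ge1$, choose $4^{Jm}\approx\sigma$. For $\sigma<1$, choose $J=0$, so that only the term $i=0$ occurs. In both cases the bound is $C\sigma^{-p_\nu}|A|_\nu$. This is equivalent to the estimate from $L_\nu^{p_\nu,1}$ to $L_\nu^{p_\nu,\infty}$.
\end{proof}

\subsection{Estimates for the pieces}
Put $\Gamma_b(p)=\max\{b(\frac p2-1),\,b(p-2)-2\}$. Fix $\varepsilon>0$, and let $\varepsilon_k=\varepsilon$ for $k<r$ and $\varepsilon_r=0$.

\begin{lemma}\label{Rows}
Let $p>2+2/m$, let $\mathcal K\subseteq\mathcal C$ be compact, and let $R\in2^\Z$. Let $S$ run over the elements of $\Lambda$ with $|S|\le R$ and a given diagonal $(t_k)$. If $f_S$ has spectrum in $S\cdot\mathcal K$, then
$$
\Big\|\sum_Sf_S\Big\|_p^p\lesssim\prod_{k}(R/t_k)^{\Gamma_{b_k}(p)+\varepsilon_k}\sum_S\|f_S\|_p^p.
$$
\end{lemma}

\begin{proof}
By dilation we may take $R=1$. We separate the terms one row at a time, for $k=2,\dots,r$.

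Consider the $S$ whose first $k-1$ rows form a given matrix $B$. Acting by $B^{-1}\oplus I$ leaves the later rows unchanged, so we may assume $B=I$. Let $(v,t)$ be the $k$th row of $S$, so that $v\in t\Z^{b_k}$ and $|v|\le1$. By \eqref{Prod}, the upper left $k\times k$ corner of any $\xi\in S\cdot\mathcal K$ is
$$
\begin{pmatrix}\alpha&\alpha x^t\\x\alpha&|xB'|^2+t^2t'^2\end{pmatrix},\qquad\alpha=B'B'^t,\quad x=v+tv'B'^{-1},
$$
with $(B',v',t')$ in a fixed compact set. The map $A_\alpha x=x\alpha$ is a symmetric operator on $\R^{b_k}$, depends linearly on $\alpha$, and satisfies $\langle A_\alpha x,x\rangle=|xB'|^2$. So the corner lies in $\Theta(v,1/t)$.

For $k<r$, apply Lemma \ref{Lossy} to the sums with a common $k$th row. For $k=r$ we have $b_r=2m$, and we apply Theorem \ref{Dec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pieces}]
Fix $T$ and change variables by $\xi\mapsto T\cdot\xi$. The term of $\mathcal Ef(\cdot,y_T)$ indexed by $S$ now has spectrum in $TS\cdot\mathcal K$ for a fixed compact $\mathcal K$. Since $\tr(TS\cdot\xi)\approx|TS|^2$ on $\mathcal K$, its multiplier has a kernel of $L^1$ norm $O(e^{-c|TS|^2})$.

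The spectra have bounded overlap. Interpolating between $L^1$ and $L^2$ gives, for $p\le2$,
$$
\|\mathcal Ef(\cdot,y_T)\|_p^p\lesssim\sum_Se^{-c|TS|^2}\|f_S\|_p^p.
$$
Integrate against $\chi(T)^\nu d_RT$ and replace $T$ by $TS^{-1}$. The resulting integral converges because $\nu>m$, and the first claim follows.

Now let $p$ be near $p_\nu$. Note that $p_\nu>2+2/m$ because $\nu>1$. Assign to each $TS$ an $S'\in\Lambda$ with $TS\in S'U$; this assignment is boundedly many to one. Group the terms by the diagonal of $S'$ and by the least $R\in\{1,2,4,\dots\}$ with $|S'|\le R$. Apply Lemma \ref{Rows} to each group, and sum using H\"older's inequality. The Gaussian factor sums over $R$, and doubling $\varepsilon$ sums over $t_1,\dots,t_{r-1}$. Only $O(1)$ values of $t_r$ occur if $j\ge1$, and $O(1+\log R)$ if $j=0$. Therefore
$$
\|\mathcal E_jf(\cdot,y_T)\|_p^p\lesssim\sum_Se^{-c|TS|^2}\prod_kt_k(TS)^{-\Gamma_{b_k}(p)-2\varepsilon_k}\|f_S\|_p^p,
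$$
where the sum is over the $S$ kept by $\mathcal E_j$.

Integrating as before produces the powers $t_k^{e_k-1}$, with
$$
e_k=2\nu-\Gamma_{b_k}(p)-(2m-b_k)-2\varepsilon_k.
$$
The convex function $b\mapsto\Gamma_b(p_\nu)+2m-b$ equals $2m<2\nu$ at $b=0$ and equals $2\nu$ at $b=2m$. So $e_k>0$ for $k<r$, provided $p$ is near $p_\nu$ and $\varepsilon$ is small. Finally $e_r=2m(p_\nu-p)$, and the integral in $t_r$ is $O(2^{-je_r})$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition \ref{Examples}]
Write $p=p_\nu$, so that $mp=2m+\nu+1$. Let $\Lambda_j$ consist of the $S\in\Lambda$ that agree with the identity except in the last row $(v,2^{-j})$, where $|v|\le1$. Then $\#\Lambda_j\approx4^{jm}$. The sets $\Omega_S=\{y_T:TS\in U\}$ have bounded overlap, and $\lambda(\Omega_S)\approx4^{j\nu}$ for $S\in\Lambda_j$.

Fix $g\ne0$ with $0\le\widehat g\in C_c^\infty(\mathcal C)$. Let $S^*$ be the transpose of the action of $S$, and put
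$$
G_j(x+iy)=4^{-jm}\sum_{S\in\Lambda_j}g(S^*x)1_{\Omega_S}(y).
$$
Then $\|G_j\|_{L^q_\nu}^q\lesssim4^{jm(p-q)}$ for each $1\le q<\infty$. Use $q=1$ and $q=2p$, together with the bounded overlap. For any finite set $\mathcal J$ of indices we obtain
$$
\sigma^p\Big|\Big\{\Big|\sum_{j\in\mathcal J}G_j\Big|>\sigma\Big\}\Big|_\nu\lesssim\sum_{j\in\mathcal J}\min\{(\sigma4^{jm})^{p-1},(\sigma4^{jm})^{-p}\}.
$$
This gives both upper bounds.

By \eqref{PW}, $\B_\nu G_j(z)=\int e^{i\langle z,\xi\rangle}d\mu_j(\xi)$ with $\mu_j=4^{-jm}\sum_{S\in\Lambda_j}S_*\mu$. Here $\mu$ is a fixed nonzero positive measure with compact support in $\mathcal C$. Let $0\le l\le j$, $S'\in\Lambda_l$, $y\in\Omega_{S'}$ and $|S'^*x|\le c_0$. On the support of $S_*\mu$,
$$
\langle y,\xi\rangle\approx|S'^{-1}S|^2\approx1+4^l|v-v'|^2,\qquad|\langle x,\xi\rangle|\lesssim c_0\langle y,\xi\rangle.
$$
Summing over $v\in2^{-j}\Z^{2m}$ and taking $c_0$ small gives
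$$
\operatorname{Re}\B_\nu G_j(x+iy)\ge\int e^{-\langle y,\xi\rangle}(1-|\langle x,\xi\rangle|)\,d\mu_j\gtrsim4^{-lm}.
$$
As $S'$ varies, these points $x+iy$ fill a set of measure $\approx4^{lm}4^{l\nu}4^{l(m+1)}=4^{lmp}$ that does not depend on $j$. Using all $l\le j$ gives the first lower bound. Using $l=0$ gives the second.
\end{proof}

\section{Decoupling Without Loss}\label{SecD}

\subsection{Setup}
Let $n=n_0+b+1$ and $q=2+4/b$. We begin with the estimate that has a loss. Its proof is the usual passage from paraboloids to cones \cite{PS,BD}.

\begin{lemma}\label{Lossy}
Let $2\le p<\infty$ and $\varepsilon>0$, and let $x$ range over the points of $K^{-1}\Z^b$ in a fixed bounded set. If $f_x$ has spectrum in $\Theta(x,K)\times\R^l$, $l\ge0$, then
$$
\Big\|\sum f_x\Big\|_p^p\lesssim K^{\Gamma_b(p)+\varepsilon}\sum\|f_x\|_p^p,\qquad \Gamma_b(p)=\max\{b(\tfrac p2-1),\,b(p-2)-2\}.
$$
\end{lemma}

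\begin{proof}
By \cite[Theorem 1.1]{BD}, H\"older's inequality and Fubini's theorem, this bound holds for the paraboloid. That is, it holds at scale $L$ for functions whose spectra project into the $O(L^{-2})$-neighborhood of the paraboloid in $\R^{b+1}$, over balls of radius $O(L^{-1})$ whose centers are bounded and $cL^{-1}$-separated.

Fix an integer $J$, and let $L$ be the largest power of $2$ with $L^J\le K$. A partition of unity in $\alpha$, at a cost of $L^{2n_0p}$, lets us assume $A_\alpha=A+O(L^{-2})$ with $A$ fixed. Consider the $x$ in a dyadic cube with corner $x_0$ and side $\ell=L^{-i}$, $i<J$. The map
$$
\xi(\alpha,x,s)\mapsto\big(\ell^{-1}A^{-1/2}A_\alpha(x-x_0),\ \ell^{-2}(\langle A_\alpha(x-x_0),x-x_0\rangle+s)\big)
$$
is linear in $\xi$. It puts the sums over the subcubes of side $\ell/L$ in the position just described. Apply the paraboloid estimate for $i=0,\dots,J-1$. Each remaining cube contains $O(1)$ points. Since $L\le K^{1/J}$, taking $J$ large proves the lemma.
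\end{proof}

For $z=(X,y,t)\in\R^n$ write $t(z)=t$. Define the quadratic polynomial $X_z:\R^b\to\R^{n_0}$ by
$$
\langle z,\xi(\alpha,x,s)\rangle=\langle\alpha,X_z(x)\rangle+ts.
$$
The map $z\mapsto X_z$ is linear and injective. The rescaling
$$
R_{x_0,\ell}\,z=\big(X_z(x_0),\ \ell(y+2tx_0),\ \ell^2t\big)
$$
has determinant $\ell^{b+2}$ and satisfies $X_{R_{x_0,\ell}z}(x)=X_z(x_0+\ell x)$. In these coordinates $\Theta(x_0,1/\ell)$ becomes $\Theta(0,1)$.

After a finite decomposition and a shear, we may assume that $x\in[1,2]^b$. We may also assume that $\mathcal A$ lies in the interior of a closed cube $\mathcal A^*$ on which $A_\alpha>0$. Fix a Schwartz function $\phi$ such that $\widehat\phi=1$ on $\Theta(0,1)$ and $\widehat\phi$ is supported in a slightly larger set of the same form, with $\alpha$ interior to $\mathcal A^*$. The sampling theorem, on a fine enough lattice, gives
$$
f_x=\sum_{v\in R_{x,1/K}^{-1}(c_0\Z^n)}c_{x,v}\,\phi(R_{x,1/K}(\cdot-v)),\qquad\sum_v|c_{x,v}|^p\lesssim K^{-b-2}\|f_x\|_p^p.
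$$
For arbitrary coefficients $c$, define $f_x$ by this formula and put $\mathcal Tc=K^{-b}\sum_xf_x$. For a set $\TT$ of pairs $(x,v)$, put $|\TT|=K^{-b}\#\TT$. Theorem \ref{Dec} follows once $\mathcal T$ is bounded, uniformly in $K$, from $\ell^p$ with this measure to $L^p$. Note that $|\mathcal Tc|\lesssim1$ when $|c|\le1$.

\begin{prop}\label{Key}
Let $\varepsilon>0$ and let $M$ be a sufficiently large power of $2$. Let $E\subseteq\R^n$ be finite and $1$-separated, and let $F=\mathcal Tc$ with $|c|\le1_\TT$. Suppose that
\begin{equation}\label{LightPackets}
\sum_{z\in E}(1+|R_{x,1/K}(z-v)|)^{-n-1}\le M\qquad\text{for all }(x,v)\in\TT.
\end{equation}
Then $\sum_{z\in E}|F(z)|^q\lesssim M^\varepsilon(|\TT|+M^{-1}\#E)$, uniformly in $K$ and $M$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Dec}]
Fix $p>q$ and $K$. Let $\mathfrak D\ge1$ be the least constant such that $\lambda^p\#E\le\mathfrak D|\TT|$ whenever $|c|\le1_\TT$ and $E$ is a finite $1$-separated subset of $\{|\mathcal Tc|>\lambda\}$. It is finite by the triangle inequality.

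Take such $c,E,\lambda$; necessarily $\lambda\lesssim1$. Let $L=C\mathfrak D\lambda^{-p}$ with $C$ large. For each $x$, the left side of \eqref{LightPackets}, summed over all $v$, is $O(\#E)$. So the pairs for which it exceeds $L$ form a set of measure $O(\#E/L)$. By the definition of $\mathfrak D$, their contribution to $\mathcal Tc$ exceeds $\lambda/2$ on at most half of $E$.

Apply Proposition \ref{Key} to the other pairs, with $M\approx L^2$ and $\varepsilon\le1/4$. The term $M^{\varepsilon-1}\#E$ is absorbed, leaving $\lambda^q\#E\lesssim L^{2\varepsilon}|\TT|$. If $2\varepsilon p\le p-q$, it follows that
$$
\lambda^p\#E\lesssim\lambda^{p-q}(\mathfrak D\lambda^{-p})^{2\varepsilon}|\TT|\lesssim\mathfrak D^{1/2}|\TT|.
$$
Hence $\mathfrak D\lesssim1$. So $\mathcal T$ has restricted weak type $(p,p)$ for every $p>q$, uniformly in $K$, and Marcinkiewicz interpolation completes the proof.
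\end{proof}

It remains to prove Proposition \ref{Key}. We pass from coarse to fine directions in steps of size $M$. If nearby points of $E$ have nearly the same $t$-coordinate, an $L^2$ martingale carries us through any number of steps at bounded cost. At the other steps we pay for Lemma \ref{Lossy} at scale $M$. The geometric fact that makes this work is that a typical point and direction meet only boundedly many steps of the second kind.

The parameters are chosen in the following order. The integers $a=20n+24$ and $J$ (from Lemma \ref{Few}) depend only on $n$. Next, $\eta>0$ is small in terms of $J$ and $\varepsilon$. Then $N_0$ is large, then $N=2P+1$ is large, and finally $M$ is large. Implicit constants may depend on all of these except $M$.

If $K<M$, the proposition follows from Lemma \ref{Lossy} and the sampling inequality $\sum_E|F|^q\lesssim\|F\|_q^q$. Otherwise, define $k_*\ge0$ by $M\le K/M^{k_*}<M^2$.

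\subsection{A martingale of directions}
Let $u=(u^1,\dots,u^N)$ be uniformly distributed in $([0,1]^b)^N$, and put $x(u)=u^1+\dots+u^N$. This lifting gives sharp dyadic cubes in $u$ together with smooth conditional densities in $x$.

For a dyadic cube $\tau$ of side $\ell$, let $x_\tau$ be the value of $x$ at its lowest corner, and put
$$
R_\tau=R_{x_\tau,\ell},\qquad\|z\|_\tau=\sup_{u\in\tau}|X_z(x(u))|\approx|R_\tau z|.
$$
Cubes of side $M^{-k}$, $0\le k\le k_*$, have \emph{level} $k$. A subscript $k$ refers to the cube $\tau_k$ of level $k$ that contains $u$. We have
\begin{equation}\label{Norms}
M^{-2i}\|z\|_k\lesssim\|z\|_{k+i}\le\|z\|_k,\qquad M^k\|z\|_k\gtrsim|y+2tx(u)|,\qquad\|z\|_k\gtrsim|t_k(z)|,
\end{equation}
where $t_k(z)=M^{-2k}t(z)$.

Let $\theta$ denote the cube of side $1/K$ containing $u$. Each $x\in K^{-1}\Z^b\cap[1,2]^b$ has $\PP(x_\theta=x)\approx K^{-b}$. Put $F_\theta=K^{-b}f_x/\PP(x_\theta=x)$ when $x_\theta$ is such an $x$, and $F_\theta=0$ otherwise. Put $F_\tau=\EE[F_\theta\mid\tau]$. Then
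$$
F_0=F,\qquad|F_\tau|\lesssim1,\qquad\EE\|F_\theta\|_{q,\theta}^q\lesssim|\TT|,
$$
where $\|f\|_{q,\tau}=\|f\circ R_\tau^{-1}\|_q$. Define
$$
F_\tau^\sharp(z,r)=\max\{|F_\tau(z+w)|:t(w)=0,\ \|w\|_\tau\le r\}.
$$

\begin{lemma}\label{Slice}
There is $C_1\ge1$ such that, if $\tau$ has level $k\le k_*$ and $M^\eta\le r\le M$, then
$$
\sup_{\|w\|_\tau\le3r}|F_\tau(z+w)|\lesssim r^n\big(F^\sharp_\tau(z,C_1r)+M^{-2}\big).
$$
\end{lemma}

\begin{proof}
Use the coordinates $R_\tau$ centered at $z$, and write $w=(w',t)$ and $\xi=(\alpha,\xi',\xi_n)$. Let $\psi_t$ be the inverse Fourier transform on $\R^{n-1}$ of $e^{it\langle A_\alpha^{-1}\xi',\xi'\rangle}$ times a fixed cutoff, equal to $1$ on the projection of the spectrum of $F_\tau$. Regarding $s$ as a function of $\xi$, we have
$$
\big(\psi_t*F_\tau(\cdot,0)\big)(w')=\big(e^{-its}(D)F_\tau\big)(w).
$$
Near the spectrum of $F_\theta$, $\theta\subseteq\tau$, the symbol $1-e^{-its}$ and its derivatives in the coordinates $R_\theta$ are $O(rM^{-2})$. So the right side is $F_\tau(w)+O(rM^{-2})$. Finally $|\psi_t|\lesssim1$, and $\psi_t(w')$ decays faster than any power of $|w'|$ for $|w'|\ge Cr$.
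\end{proof}

Take $\alpha$ and $s$ independent of $u$ and of each other. The variable $\alpha$ is the average of $N$ independent uniform points of $\mathcal A^*$, and $s$ is the sum of $N$ independent uniform points of $[-\frac12,\frac12]$. Let $\omega$ be the density of $\xi(\alpha,x(u),s)$ on $\R^n$, and put $\varpi=\sqrt\omega$.

In the variables $(\alpha,x,s)$, the density $\omega$ is a smooth positive factor times a product of B-splines. Each spline is $C^{N-2}$, is positive inside its support, and is a multiple of the $2P$th power of the distance near each endpoint. Hence
\begin{equation}\label{Spline}
|\partial^\gamma\varpi|\lesssim\varpi^{1-|\gamma|/P}\qquad(|\gamma|<P).
\end{equation}

Let $\widehat B=\varpi$. For a finite measure $g$, put
$$
B_\tau g=B*(R_\tau)_*g,\qquad Q_\tau(g)=\|B_\tau g\|_2^2,\qquad \langle f,g\rangle=\int f\,d\bar g.
$$
Up to a constant factor, $Q_k$ is the quadratic form with convolution kernel
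\begin{equation}\label{Kernel}
\kappa_k(w)=\beta(t_k(w))\,\EE\big[e^{i\langle\alpha,X_w(x(u))\rangle}\,\big|\,\tau_k\big],\qquad\beta(t)=\EE e^{its}.
\end{equation}
We have $|\kappa_k(w)|\lesssim(1+\|w\|_k)^{2-N}$.

The second factor in \eqref{Kernel} is a martingale in $k$. So $\EE[\kappa_{k+1}\mid\tau_k]$ is given by \eqref{Kernel} with $\beta(t_{k+1}(w))$ in place of $\beta(t_k(w))$. In the coordinates $R_k$, it is the Fourier transform of a density whose derivatives of order $i\le N-2$ have $L^1$ norm $O(M^{2i})$. Consequently
\begin{equation}\label{Step}
\big|\EE[\kappa_{k+1}(w)\mid\tau_k]-\kappa_k(w)\big|\lesssim\min\big\{|t_k(w)|,\ (1+M^{-2}\|w\|_k)^{2-N}\big\}.
\end{equation}

For a cube $\sigma$ of side at least $1/K$, let $\Pi_\sigma$ be a Fourier multiplier with $\Pi_\sigma F_\sigma=F_\sigma$. We take its symbol, in the coordinates $R_\sigma$, to be a fixed smooth function with compact support on which $\alpha$ is interior to $\mathcal A^*$.

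\begin{lemma}\label{Window}
Let $\sigma$ run over the subcubes of $\tau$ whose side is smaller by a factor $M'\in[M,M^2]$, and let $\EE'$ denote the average over $\sigma$. If $|H_\sigma|\lesssim1$ and $g$ is a finite measure of total variation $\|g\|_1$, then
$$
|\EE'\langle\Pi_\sigma H_\sigma,g\rangle|\lesssim M^\eta\|B_\tau g\|_{q'}\big(\EE'\|H_\sigma\|_{q,\sigma}^q\big)^{1/q}+M^{-1}\|g\|_1.
$$
\end{lemma}

\begin{proof}
By rescaling, let $\tau$ be the unit cube. The $\sigma$ with $x_\sigma$ within $M'^{-1/2}$ of the boundary of $[0,N]^b$ have total probability $O(M^{-1})$. They contribute the last term.

For the other values $x$ of $x_\sigma$, let $H_x$ be the average of the $H_\sigma$ with $x_\sigma=x$. Let $\Pi_x$ be their common multiplier, and put $\pi_x=M'^b\,\PP(x_\sigma=x)$. On the support of the symbol of $\Pi_x$, the function $\varpi$ is comparable to a constant $\varpi_x$, and $\pi_x\lesssim\varpi_x^2\lesssim1$. The multiplier $\varpi^{-1}(D)\Pi_x$ has norm $O(\varpi_x^{-1})$ on $L^q$. Hence $G_x=\pi_x\varpi^{-1}(D)\Pi_xH_x$ satisfies
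$$
\|G_x\|_q^q\lesssim\pi_x^{q/2}\|H_x\|_q^q\lesssim\pi_x\|H_x\|_q^q.
$$
The remaining part of the pairing equals $\int(M'^{-b}\sum_xG_x)\overline{B*g}$. By Lemma \ref{Lossy} and Jensen's inequality,
$$
\Big\|M'^{-b}\sum_xG_x\Big\|_q^q\lesssim M'^{\,\eta-b-2}\,\EE'\|H_\sigma\|_q^q=M'^{\,\eta}\,\EE'\|H_\sigma\|_{q,\sigma}^q.
$$
H\"older's inequality finishes the proof.
\end{proof}

\subsection{Counting the exceptional levels}
Define
$$
\mu_\tau(z)=\sum_{z'\in E}(1+\|z-z'\|_\tau)^{-n-1}.
$$
This increases as $\tau$ shrinks, and $\mu_\tau(z)\le(1+\|z-z'\|_\tau)^{n+1}\mu_\tau(z')$. For $z\in E$ and a given $u$, we use the following terms.
\begin{itemize}
\item $z$ is \emph{light} at level $k$ if $\mu_k(z)\le M^{n+2}$, and \emph{heavy} if $\mu_k(z)>M^{3n+4}$. It is \emph{newly heavy} at the first level at which it is heavy.
\item $z$ is \emph{spread} at level $k$ if it is not heavy and some $z'\in E$ satisfies $\|z-z'\|_k\le M^3$ and $|t_k(z-z')|\ge M^{-a}$.
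\item The level $k$ is \emph{marked} for $z$ if $z$ is light at level $k$ and some $z^*\in E$ satisfies
\begin{equation}\label{Marked}
\|z-z^*\|_k\le M^7,\qquad|t_k(z-z^*)|\ge M^{-a}/2.
\end{equation}
\end{itemize}
Three facts follow at once.
\begin{enumerate}
\item[(a)] At any level, a light point and a heavy point are at distance at least $M^2-1$.
\item[(b)] If $z$ is light at level $k$ and within distance $M^6$ of a spread point, then $k$ is marked for $z$.
\item[(c)] If $z$ is not light at level $k$, then $|F_\sigma(y)|\lesssim M^{-1}$ whenever $\sigma\subseteq\tau_k$ and $\|y-z\|_\sigma\le M^{1/2}$. Indeed, by \eqref{LightPackets}, for $\theta\subseteq\sigma$ the center $v$ of every packet of $F_\theta$ satisfies $\|z-v\|_\theta\gtrsim M$.
\end{enumerate}

\begin{lemma}\label{Few}
There is $J=J(n)$ such that
$$
\sum_{z\in E}\PP(\text{more than $J$ levels are marked for $z$})\lesssim M^{-1}\#E.
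$$
\end{lemma}

\begin{proof}
Let $\mathcal N_l(z,r)=\#\{z'\in E:\|z-z'\|_l\le r\}$, which increases with $l$. Put
$$
k_1=8n+a+20,\qquad k_2=2k_1+a+9,\qquad I=(2k_1+10)(n+1)+n+2,
$$
and $W_i=5^iM^{2k_1+8}$ for $0\le i\le I$. If $z$ is light at level $l$, then $\mathcal N_l(z,5W_I)\le M^I$.

Given $k\ge k_2$, write $l=k-k_1$ and $l'=k-k_2$. Call $z$ \emph{$i$-quiet} for $k$ if it is light at level $l$ and
$$
\mathcal N_l(z,5W_i)\le M^2\mathcal N_{l'}(z,W_i).
$$
This condition depends only on $\tau_l$. If $z$ is light at level $l$, then by pigeonholing $\mathcal N_l(z,5W_i)\le M\mathcal N_l(z,W_i)$ for some $i$. So either $z$ is $i$-quiet, or $\mathcal N_l(z,W_i)>M\mathcal N_{l'}(z,W_i)$. For fixed $z,u,i$, the second alternative occurs for at most $k_2I$ values of $k$.

Take $J=k_2+k_2I(I+1)$. It now suffices to fix $i$ and bound by $O(M^{-1}\#E)$ the expected number of pairs $(z,k)$ such that $k$ is marked for $z$ and $z$ is $i$-quiet for $k$.

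Fix $k$ and $\tau_l$, and write $W=W_i$. Let $Z$ be a maximal set of $i$-quiet points that is $W$-separated in $\|\cdot\|_{l'}$. Say that $z_0\in Z$ is \emph{attached} to $z^*\in E$ at $u\in\tau_l$ if \eqref{Marked} holds for some $z$ with $\|z-z_0\|_{l'}\le W$. In that case \eqref{Norms} shows that $w=z_0-z^*=(X,y,t)$ satisfies
\begin{equation}\label{Attached}
|y+2tx(u)|\lesssim M^{k+7},\quad|t|\gtrsim M^{2k-a},\quad\|w\|_l\le2W,\quad\|w\|_{l'}\ge5W.
\end{equation}
The first two bounds confine $x(u)$ to a ball of radius $O(M^{a+7-k})$. Given $\tau_l$, this has probability $O(M^{a+7-k_1})$. Also, for each $u$, at most $O(M^{8n+9})$ points $z$ that are light at level $k$ satisfy $\|z-z^*\|_k\le M^7$.

Next we count the $z_0$ attached to a given $z^*$ at some $u\in\tau_l$. Their $\|\cdot\|_{l'}$-balls of radius $W$ have bounded overlap. By \eqref{Attached}, the points of $E$ in these balls are counted by $\mathcal N_l(z^*,3W)$ but not by $\mathcal N_{l'}(z^*,3W)$. Each ball contains at least
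$$
M^{-2}\mathcal N_l(z_0,5W)\ge M^{-2}\mathcal N_l(z^*,3W)
$$
points of $E$. So the number of such $z_0$ is at most
$$
CM^2\Big(1-\frac{\mathcal N_{l'}(z^*,3W)}{\mathcal N_l(z^*,3W)}\Big)\le CM^2\log\frac{\mathcal N_l(z^*,3W)}{\mathcal N_{l'}(z^*,3W)},
$$
and it is zero unless $\mathcal N_l(z^*,3W)\le M^I$. For fixed $u$, the sum of these logarithms over $k$ telescopes to $O(\log M)$. The expected number of pairs is therefore
$$
\lesssim M^{8n+9}\,M^{a+7-k_1}\,M^2\log M\cdot\#E\lesssim M^{-1}\#E.\qedhere
$$
\end{proof}

\subsection{The stopped evolution}
For $0\le j\le J+1$, put $D_j=M^{5+j\eta}$ and $r_j=C_1^jM^\eta$. We may assume $M^{\eta/2}D_j\le M^6$ and $r_j\le M^{2\eta}\le M^{1/4}$.

For $k<k_*$, let $S^j_k$ be the set of $z\in E$ with the following properties:
\begin{itemize}
\item $z$ is light at level $k$;
\item $z$ is within $\|\cdot\|_k$-distance $M^{\eta/2}D_j$ of a point that is spread at level $k$;
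\item at least $j+1$ and at most $J$ of the levels $0,\dots,k$ are marked for $z$.
\end{itemize}
Let $U^{j+1}_{k+1}$ be a maximal subset of $S^j_k$ that is $1$-separated in $\|\cdot\|_{k+1}$, chosen as a function of $\tau_{k+1}$. Let $U^0_0=E$, and let all other $U^j_k$ be empty. In particular, $U_k^{J+1}=\emptyset$ for all $k$. By (b), for fixed $j$ and $u$, each $z$ lies in $U_k^j$ for at most $J$ values of $k$.

Fix $j\le J$. For $k<k_*$, define
$$
\rho_k(y)=C_2\sum_{z\text{ newly heavy}}\Big\langle\frac{R_k(y-z)}{M}\Big\rangle^{-N_0}+C_2\sum_{z\text{ spread}}\Big\langle\frac{R_k(y-z)}{D_j}\Big\rangle^{-N_0},
$$
where both conditions refer to level $k$. Choose $C_2$ so that $\rho_k\ge2$ within distance $M$ of a newly heavy point and within distance $D_j$ of a spread point. Put $h_k=\zeta(\rho_k)$. Here $\zeta:[0,\infty)\to[0,1]$ is smooth, $\zeta(\rho)\approx\min\{\rho,1\}$, and $\zeta=1$ on $[2,\infty)$. Put $h_{k_*}=1$.

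The next lemma is a G\aa rding inequality. Its point is that the coefficient of $Q_k(d)$ is exactly $1$. Let $\vartheta(w)=\langle w\rangle^{-N_0-n-1}$.

\begin{lemma}\label{Garding}
Let $k<k_*$ and $d=\sum d_i\delta_{y_i}$. Suppose that $\sum_i\vartheta(R_k(y-y_i))\lesssim M^{4n+5}+\rho_k(y)$ for all $y$. Then
$$
Q_k((1-h_k)d)+\tfrac12Q_k(h_kd)\le Q_k(d)+C\sum_ih_k(y_i)|d_i|^2.
$$
\end{lemma}

\begin{proof}
Use the coordinates $R_k$ and drop the subscript. We may assume $\rho>0$. We have $|\partial^\gamma\rho|\lesssim M^{-|\gamma|}\rho$ and $\rho(y')\lesssim\langle y-y'\rangle^{N_0}\rho(y)$. Hence, for $\gamma\ne0$,
\begin{equation}\label{hder}
|\partial^\gamma h(y')|\lesssim M^{-|\gamma|}\langle y-y'\rangle^{2N_0}\frac{h(y)}{1+\rho(y)}.
\end{equation}

Let $G=B*d$ and $Y=hG-B*(hd)$. The left side of the claimed inequality equals
$$
\int|(1-h)G+Y|^2+\tfrac12|hG-Y|^2\le\int|G|^2-\tfrac14\int h|G|^2+11\int\frac{|Y|^2}{h}.
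$$
We have $Y(y)=\sum d_iB(y-y_i)(h(y)-h(y_i))$. Expand $h$ about $y$ to order $T=2n+3$. The term of order $\gamma$, $1\le|\gamma|<T$, is a constant times $\partial^\gamma h\cdot((\partial^\gamma\varpi)^\vee*d)$.

Put $\delta=M^{-T}$ and $\widehat{m_\gamma}=\partial^\gamma\varpi/(\varpi+\delta)$. Then
$$
(\partial^\gamma\varpi)^\vee*d=m_\gamma*G+\delta\,m_\gamma*d.
$$
By \eqref{Spline}, $|m_\gamma|\lesssim\delta^{-(T+N_0+n+1)/P}\vartheta\le M^{1/2}\vartheta$ when $P$ is large. For the Taylor remainder, use \eqref{hder} and $|B(w)|\lesssim\langle w\rangle^{1-P}$. Altogether,
$$
|Y|\lesssim M^{-1/2}h\,(\vartheta*|G|)+M^{-T}\frac h{1+\rho}\sum_i|d_i|\vartheta(\cdot-y_i).
$$
The Cauchy--Schwarz inequality, the hypothesis, and the bound $\vartheta*h\lesssim h$ give
$$
\int\frac{|Y|^2}h\lesssim M^{-1}\int h|G|^2+\sum_ih(y_i)|d_i|^2.
$$
The first term is absorbed when $M$ is large.
\end{proof}

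For each $z\in U^j_k$, fix $w_k(z)$, depending only on $\tau_k$, with $t(w_k(z))=0$ and $\|w_k(z)\|_k\le r_j$. Consider measures
$$
g_k=\sum_{z\in U^j_k}g_k(z)\,\delta_{z+w_k(z)},\qquad\|g\|_p^p=\sum_k\EE\sum_z|g_k(z)|^p,
$$
whose coefficients depend only on $\tau_k$. We call each term a \emph{source} and call $z$ its \emph{base}. Starting from $d'_{-1}=0$, define
$$
d_k=d'_{k-1}+g_k,\qquad o_k=h_kd_k,\qquad d_k'=(1-h_k)d_k.
$$
Thus $o_k$ is the part that stops at level $k$. Since $F_k$ is a martingale and $d'_{k_*}=0$,
\begin{equation}\label{Stopping}
\sum_k\EE\langle F_k,g_k\rangle=\sum_k\EE\langle F_k,o_k\rangle.
\end{equation}

\begin{lemma}\label{Evolution}
We have $\sum_k\EE\|B_ko_k\|_{q'}^{q'}\lesssim r_j^n\|g\|_{q'}^{q'}$.
\end{lemma}

\begin{proof}
The map $g\mapsto(B_ko_k)$ is linear. The estimate with exponent $1$ is immediate, because the $o_k$ divide the mass of each source. By the Riesz--Thorin theorem, it suffices to prove
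\begin{equation}\label{Energy}
\sum_k\EE Q_k(o_k)\lesssim r_j^n\|g\|_2^2.
\end{equation}
Each base carries at most $J$ sources. A nonzero source in $d_k'$ has a base that is neither heavy nor spread at level $k$. We follow $Q$ through the three operations.

\emph{Stopping.} Each base occurring in $d_k$ is either newly heavy or not heavy at level $k$. Sources with newly heavy bases contribute $O(\rho_k(y))$ to the sum in Lemma \ref{Garding}. The others contribute $O(M^{n+1}M^{3n+4})$, as one sees by comparing with $\mu_k$ at the non-heavy point nearest to $y$. So the lemma applies. Summed over $k$, its error terms for a given source are at most a constant times the squared modulus of its initial coefficient. Their total expectation is $O(\|g\|_2^2)$.

\emph{Refining.} Let $w$ be the difference of two sources in $d_k'$, with bases $z$ and $z'$. Then $t(w)=t(z-z')$. Since $z$ is not spread, either $|t_k(w)|<M^{-a}$ or $\|z-z'\|_k>M^3$. In both cases, the geometric mean of the two bounds in \eqref{Step} is at most
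$$
CM^{-3n-4}\,\psi(t_k(z-z'))\,(1+\|z-z'\|_k)^{-n-1},\qquad\psi(t)=\min\{|t|^{1/4},|t|^{-1}\}.
$$
The first case uses $a/4=5n+6$, and the second uses that $N$ is large. Now $\sum_k\psi(t_k(z-z'))\lesssim1$. So the sum of this bound over $z'$, and over the levels at which $z$ is not heavy, is $O(1)$. Schur's test gives
$$
\sum_k\big|\EE Q_{k+1}(d'_k)-\EE Q_k(d_k')\big|\lesssim\|g\|_2^2.
$$

\emph{Adding sources.} Since $U_k^j$ is separated, $Q_k(g_k)\lesssim r_j^n\sum_z|g_k(z)|^2$. It remains to bound the cross term between $g_k$ and $d'_{k-1}$, which occurs only for $j\ge1$.

A base $z$ of $g_k$ is within $\|\cdot\|_{k-1}$-distance $M^{-\eta/2}D_j$ of a spread point. A nonzero source of $d'_{k-1}$, with base $z'$, is at distance at least $D_j$ from every spread point. Thus $\|z-z'\|_{k-1}\ge M^5/2$. By \eqref{Norms}, the kernel $\kappa_k$ between these two sources is at most
$$
C\|z-z'\|_{k-1}^{1-N/2}\lesssim M^{-3n-4}(1+\|z-z'\|_{k-1})^{-n-1}.
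$$
Neither base is heavy at level $k-1$, and each $z$ enters at most $J$ times. By Schur's test, the cross terms have total expectation $O(\|g\|_2^2)$.

Adding these estimates over $k$, the terms $\EE Q_k(d_k')$ telescope, and \eqref{Energy} follows.
\end{proof}

\subsection{Proof of Proposition \ref{Key}}
Put
$$
\Phi_j=\sum_k\EE\sum_{z\in U^j_k}F_k^\sharp(z,r_j)^q.
$$
Then $\Phi_0\ge\sum_E|F|^q$ and $\Phi_{J+1}=0$. We claim that
\begin{equation}\label{Recursion}
\Phi_j\lesssim M^{C_3\eta}\big(\Phi_{j+1}+|\TT|+M^{-1}\#E\big),
\end{equation}
where $C_3$ depends only on $n$. Iterating $J+1$ times proves the proposition, once $C_3(J+1)\eta\le\varepsilon$.

Choose $w_k(z)$ to attain the maximum in $F_k^\sharp(z,r_j)$. Choose $g_k(z)$ of modulus $F_k^\sharp(z,r_j)^{q-1}$ so that the left side of \eqref{Stopping} equals $\Phi_j$. Then
$$
\|g\|_{q'}^{q'}=\Phi_j,\qquad|g_k(z)|\lesssim1,\qquad\sum_k\EE\|o_k\|_1\le\|g\|_1\lesssim\#E.
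$$

For $k<k_*$, let $H_{k+1}$ be the restriction of $F_{k+1}$ to the set of points within $\|\cdot\|_{k+1}$-distance $2r_j$ of $S^j_k$. Then
\begin{equation}\label{Split}
\EE\langle F_k,o_k\rangle=\EE\langle\Pi_{k+1}H_{k+1},o_k\rangle+\EE\langle\Pi_{k+1}(F_{k+1}-H_{k+1}),o_k\rangle.
\end{equation}
We show that the last terms sum to $O(M^{-1}\#E)$. The function $\Pi_{k+1}(F_{k+1}-H_{k+1})$ is bounded. Consider a source in $o_k$ with base $z$. There are three cases.

\emph{Case 1: $z\in S^j_k$, or $z$ is not light at level $k$.} The function is $O(M^{-1})$ at the source. This follows from the rapid decay of the kernel of $\Pi_{k+1}$, together with (c) when $z$ is not light.

\emph{Case 2: $z$ is light and farther than $M^{\eta/2}D_j$ from every spread point.} For fixed $u$, we claim that the values of $h_k$ at the source, summed over all such levels $k$, total $O(M^{-1})$. Let $k_0$ be the last of these levels.

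Each $z'\in E$ is newly heavy at most once. If this happens by level $k_0$, then $\|z-z'\|_{k_0}\ge M^2-1$ by (a). Also, each $z'$ is spread at $O(M^{6n+7})$ levels. Indeed, it has $O(M^{6n+7})$ neighbors within distance $M^3$ at its last non-heavy level, and each neighbor can make it spread at only $O(1)$ levels. The sum is therefore at most
$$
C\big(M^{-(N_0-2n-2)}+M^{6n+7}M^{-\eta(N_0-n-1)/2}D_j^{n+1}\big)\mu_{k_0}(z)\lesssim M^{-1},
$$
since $N_0$ is large. So the total expected mass in this case is $O(M^{-1}\#E)$.

\emph{Case 3: $z$ is light and within $M^{\eta/2}D_j$ of a spread point, but $z\notin S^j_k$.} By (b), the level $k$ is marked for $z$. At least $j$ earlier levels were marked before the source entered. Since $z\notin S^j_k$, more than $J$ levels are marked for $z$. By Lemma \ref{Few}, the total expected mass in this case is $O(M^{-1}\#E)$.

Apply Lemma \ref{Window} to the first term on the right of \eqref{Split}. For $k=k_*$, apply it directly to $\langle F_k,o_k\rangle$, with $\sigma=\theta$ and $H_\theta=F_\theta$. Lemma \ref{Slice} gives
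$$
\|H_{k+1}\|_{q,k+1}^q\lesssim r_j^{n+nq}\sum_{z\in U^{j+1}_{k+1}}\big(F^\sharp_{k+1}(z,r_{j+1})^q+M^{-2}\big),
$$
and $\sum_k\EE\,\#U^{j+1}_{k+1}\le J\#E$. Combining \eqref{Stopping}, H\"older's inequality and Lemma \ref{Evolution}, we obtain
$$
\Phi_j\lesssim M^{C\eta}\,\Phi_j^{1/q'}\big(\Phi_{j+1}+|\TT|+M^{-1}\#E\big)^{1/q}+M^{-1}\#E,
$$
with $C$ depending only on $n$. Since $\Phi_j$ is finite, this gives \eqref{Recursion}. \qed

\section{Bounded Domains and the Kolmogorov and Zygmund Inequalities}\label{SecC}

The first proof follows the transfer principle of \cite{BB,BGN}.

\begin{proof}[Proof of Corollary \ref{Bounded}]
Let $e$ be the unit of the Jordan algebra of $\Omega$, and let $\Psi(z)=i(e+z)(e-z)^{-1}$ be the Cayley map from $D$ onto $T_\Omega$. By \cite[Chapters X and XIII]{FK}, the map
$$
F\mapsto c\,(F\circ\Psi)\,\Delta(e-z)^{-\nu-m-1}
$$
is unitary between the weighted $L^2$ spaces and intertwines the two projections. Call $A\subseteq D$ \emph{good} if $|\Delta(e-z)|$ is bounded below on $A$. On a good set, both the multiplier and the ratio of the two measures are bounded above and below. So a Lorentz estimate for $1_A\B_\nu1_A$ on $D$ is equivalent to the same estimate for $1_{\Psi(A)}\B_\nu1_{\Psi(A)}$ on $T_\Omega$.

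For $z,w\in\overline D$, the polynomial $\zeta\mapsto\Delta(e-\zeta z)\Delta(e-\zeta w)$ is nonzero at $0$, and hence at some point of the unit circle. By compactness, $D$ has a finite partition $\{A_i\}$ such that every union $A_i\cup A_j$ has a good rotation. Rotations commute with $\B_\nu$, so an estimate on $T_\Omega$ passes to $D$.

Conversely, bounded subsets of $T_\Omega$ are images of good sets. An estimate on $D$ therefore gives the estimate for the truncation of $\B_\nu$ to $T_\Omega\cap\{|z|<1\}$. Dilation and Fatou's lemma remove the truncation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{KZ}]
The weighted measure of $D$ is finite, so $L^{p,\infty}_\nu\subseteq L^s_\nu$ for $s<p$. By H\"older's inequality,
$$
\|f\|_{L^{p,1}_\nu}\lesssim1+\sum_{k\ge1}2^k|\{|f|>2^k\}|_\nu^{1/p}\lesssim1+\Big(\sum_{k\ge1}2^{kp}k^\alpha|\{|f|>2^k\}|_\nu\Big)^{1/p}
$$
when $\alpha>p-1$. Both statements now follow from Corollary \ref{Bounded}.
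\end{proof}

\end{document}
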